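\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\hC}{\widehat{\mathcal C}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\tA}{{\widetilde A}}
\newcommand{\tR}{{\widetilde R}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\z}{{\mathfrak z}}
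\newcommand{\eps}{\varepsilon}

\title{Nevo's generalized lower bound conjecture\\ holds up to a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nevo (2009) attached to every homology sphere a hierarchy of vectors $g^{(1)},g^{(2)},\dots$, which begins with Gal's $\gamma$-vector and ends with the $g$-vector. He conjectured that $g^{(m)}\geq 0$ whenever the sphere has no missing faces of dimension larger than $m$. We prove that every such $\Z/2\Z$-homology sphere, of any dimension, satisfies $g^{(i)}\geq 0$ for all $i\geq 6m+3$. The linear dependence on $m$ is optimal. It follows that the smallest middle $g$-number of such a $(d-1)$-sphere is $(m+1)^{\Theta(d/m)}$ once $d/m$ exceeds an absolute constant, and that the $h$-polynomial has no zeros on an arc of the unit circle whose length is of order $1/m$. The proof uses nilpotent matrices of linear forms and the Steenrod construction in characteristic two.
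\end{abstract}

\section{Introduction}

How much can the Generalized Lower Bound Theorem be improved for a sphere whose missing faces are all small? That theorem, conjectured by McMullen and Walkup \cite{MW}, says that the $g$-numbers of a $(d-1)$-sphere are nonnegative. It is due to Stanley \cite{Stanley80} for polytopes and was extended to $\Z/2\Z$-homology spheres in \cite{Adi,PP,APP,KX}. The spheres that attain equality, or nearly do, tend to have large missing faces. This was shown by Murai and Nevo \cite{MN} for $g_k=0$, and it is visible in the classification results of Nevo and Novinsky \cite{NN} and of Novik and Zheng \cite{NZ1} for $g_k=1$.

Nevo \cite{Nevo} proposed a complete answer. Let $S(m,d-1)$ be the class of $\Z/2\Z$-homology $(d-1)$-spheres with no missing faces of dimension larger than $m$. Put $[a]=1+t+\dots+t^{a-1}$ and
\[P_{d,i}(t)=[i+1]^q\,[\rho+1],\qquad\text{where } d=qi+\rho \text{ and } 0\leq \rho<i.\]
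This is the $h$-polynomial of a join of boundaries of simplices, denoted $K(i,d-1)$. The $h$-polynomial of a $(d-1)$-sphere $\Delta$ is symmetric, so it has a unique expansion
\begin{equation}\label{eq:expansion}
h(\Delta,t)=\sum_{0\leq j\leq d/2} g^{(i)}_j(\Delta)\; t^jP_{d-2j,i}(t).
\end{equation}
For $i\geq d$, the vector $g^{(i)}$ is the $g$-vector, while $g^{(1)}$ is the $\gamma$-vector. The condition $g^{(i)}\geq 0$ becomes stronger as $i$ decreases. Nevo's conjecture \cite[Conjecture 1.5]{Nevo} is that $g^{(m)}\geq 0$ on $S(m,d-1)$.\footnote{Nevo states it for integral homology spheres. We follow \cite{NZ1,NZ2} in using the larger class of $\Z/2\Z$-homology spheres.} The case $m=1$ is Gal's conjecture \cite{Gal}, which contains the Charney--Davis conjecture \cite{CD}.

Earlier work in this direction includes the theorem of Davis and Okun \cite{DO} on flag $3$-spheres, and the fact that $K(m,d-1)$ minimizes the $f$- and $h$-numbers in $S(m,d-1)$ \cite{GKN,Nevo}. Novik and Zheng asked whether it also minimizes the $g$-numbers \cite[Question 6.4]{NZ1}, which would follow from Nevo's conjecture. In \cite{NZ2} they bounded the $g$-numbers from below in terms of independence numbers, and they showed that an initial segment of the $g$-vector is a level sequence. For $m\geq 2$, we know of no earlier result giving $g^{(i)}\geq 0$ on $S(m,d-1)$ with $i$ independent of $d$.

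We prove such a result, with $i$ linear in $m$. For every $\Delta\in S(m,d-1)$, the following statements hold.
\begin{enumerate}
\item If $N\geq 3(m+1)$ is a power of two, then $g^{(N-1)}(\Delta)\geq 0$. Hence $g^{(i)}(\Delta)\geq0$ for all $i\geq 6m+3$; see Theorem~\ref{thm:main}.
\item Each $g$-number of $\Delta$ is at least the corresponding $g$-number of $K(6m+3,d-1)$. For $d\geq 36m+18$, this determines the logarithm of the minimum of $g_{\lfloor d/2\rfloor}$ on $S(m,d-1)$ up to an absolute constant factor; see Corollary~\ref{cor:g}.
\item The polynomial $h(\Delta,t)$ has no zeros with $|t|=1$ and $|\arg t|<\pi/(3m+2)$; see Corollary~\ref{cor:arc}.
\end{enumerate}
For instance, when $d=2k$, the last coordinate of the first statement reads
\[g_k-g_{k-N+1}+g_{k-N}-g_{k-2N+1}+g_{k-2N}-\cdots\geq 0\qquad\text{for every } N\geq 6m+4.\]
For $N=2$, the left-hand side is the Charney--Davis quantity. We do not prove Nevo's conjecture in its sharp form. However, only the constant factor is lost: $6m+3$ cannot be replaced by $m-1$, because $g_1^{(m-1)}(K(m,d-1))<0$ when $m\geq 2$ divides $d$.

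Here is an outline of the proof. We let commuting matrices of linear forms act on a free module over the Stanley--Reisner ring, and we require some of them to have vanishing $N$-th power. This produces a complex whose Euler characteristic is a multiple of $g^{(N-1)}_j$. Suppose that it has a nonzero cohomology class $x$ below the middle degree, and let $y$ be a dual class. Since Frobenius does not kill the fundamental class of $\Delta$, the Steenrod squares of $x$ and $y$ pair nontrivially. On the other hand, if the matrices are generic, then $x$ survives in their universal noncommutative deformation. After this deformation, the bound on missing faces forces the square of $y$ to come from so low a degree that the pairing vanishes. In two borderline cases the argument gives slightly less, but still enough to fix the sign of the Euler characteristic.

Several ingredients have a history. Reading a face-number inequality as the concentration of cohomology with noncommutative coefficients is the strategy of Davis and Okun \cite{DO}. Squaring in characteristic two was introduced to this subject by Papadakis and Petrotou \cite{PP}; see \cite{AKOPP} for the role of Frobenius. Matrices of linear forms with a prescribed $N$-th power appear in \cite{BaH}. Our use of division algebras to make ranks discrete is modeled on work on the Atiyah conjecture, such as \cite{FL}.

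Section~2 contains background material and defines the complexes. In Section~3 we construct the generic matrices, and in Section~4 we prove a vanishing lemma over the polynomial ring. Section~5 studies squares of cocycles. The main theorem and its corollaries are proved in Section~6, and Section~7 lists some open problems.

\section{Preliminaries}

\subsection{Spheres and Nevo's $g$-numbers}
A \emph{missing face} of a simplicial complex is an inclusion-minimal non-face. A \emph{$(d-1)$-sphere} will mean a pure $(d-1)$-dimensional complex in which the link of each face $G$, including $G=\emptyset$, has the $\Z/2\Z$-homology of a sphere of dimension $d-1-|G|$. Its $h$-polynomial is $h(\Delta,t)=\sum_j h_jt^j=\sum_{G\in\Delta}t^{|G|}(1-t)^{d-|G|}$, and $g_j=h_j-h_{j-1}$ for $j\leq d/2$.

\begin{proposition}[{\cite[Proposition 1.6]{Nevo}}]\label{prop:hierarchy}
If $g^{(i)}(\Delta)\geq 0$, then $g^{(i+1)}(\Delta)\geq0$.
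\end{proposition}

We will need a formula for the coefficients in \eqref{eq:expansion}.

\begin{lemma}\label{lm:coefficient}
Let $N\geq 2$ and $0\leq j\leq d/2$. Write $d-2j=(r-1)(N-1)+a-1$ with $r\geq1$ and $1\leq a\leq N-1$, and put $j'=j-(N-a)$, so that $j+j'=d-r(N-1)$. If $h(\Delta,t)/[N]^r=\sum_\ell\eta_\ell t^\ell$, where $\eta_\ell=0$ for $\ell<0$, then
\[g_j^{(N-1)}(\Delta)=\eta_j-\eta_{j'}.\]
\end{lemma}
\begin{proof}
By linearity, it suffices to compute $\eta_j-\eta_{j'}$ with $t^iP_{d-2i,N-1}$ in place of $h(\Delta,t)$. The result is $0$ for $i>j$ and $1$ for $i=j$. Let $i<j$ and $a'=a+2(j-i)$. If $a'\geq N$, then $\sum\eta_\ell t^\ell$ is a polynomial symmetric about $(j+j')/2$, so $\eta_j=\eta_{j'}$. Otherwise it equals $t^i(1-t^{a'})/(1-t^N)$. Since $0<j-i<a'$ and $j'<i$, we then have $\eta_j=\eta_{j'}=0$.
\end{proof}

\subsection{The Stanley--Reisner ring}
From now on, fix $\Delta\in S(m,d-1)$, a power of two $N\geq 3(m+1)$, and an integer $r\geq 1$. Put
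\[s=d+r.\]
Let $\F$ be the algebraic closure of $\Z/2\Z$. Let $A=\F[x_1,\dots,x_n]$ have one variable for each vertex, and let $R=A/I$ be the Stanley--Reisner ring of $\Delta$, with graded maximal ideal $\m$. Its Hilbert series is $h(\Delta,t)/(1-t)^d$. We use three standard facts; see \cite[Chapter 5]{BH} and \cite[Exercise 17.11]{Eis}.
\begin{enumerate}
\item[(R1)] $R$ is Cohen--Macaulay of dimension $d$, and $H^d_\m(R)$ is isomorphic, with no shift, to the graded dual of $R$.
\item[(R2)] The Frobenius map $\Fr$ is nonzero on the line $H^d_\m(R)_0$. Indeed, this line is $\widetilde H^{d-1}(\Delta;\F)$, and $\Fr$ squares the values of a cochain.
\item[(R3)] $R$ has a finite graded free resolution $F$ over $A$ in which $F_0=A$ and $F_i$ is generated in degrees at most $Ni/3$. The Taylor resolution has this property, because $I$ is generated by monomials of degree at most $m+1$.
\end{enumerate}
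The assumption on missing faces enters only through (R3).

We also need first-order deformations. Let $\eps$ be a variable of degree $0$, and define
\[\tR=R[\eps]/(\eps^2),\qquad \tA=A[\eps]/(\eps^2,\eps I)=A\oplus\eps R.\]
The rings $A$, $\tR$, and $R$ are quotients of $\tA$. Note that the map $\eps:R\to\tR$ factors through $\tA$.

\subsection{Matrices of linear forms}
Let $B$ be a graded quotient of $\tA$. A \emph{$B$-system} on a vector space $V$ consists of elements $\xi_1,\dots,\xi_s\in B_1\otimes\End(V)$ that satisfy
\begin{equation}\label{eq:relations}
\xi_i\xi_j=\xi_j\xi_i\quad\text{for all } i,j,\qquad\qquad \xi_1^N=\dots=\xi_r^N=0
\end{equation}
in $B\otimes\End(V)$. It makes $B\otimes V$ a graded module over
\[C=\F[\xi_1,\dots,\xi_s]/(\xi_1^N,\dots,\xi_r^N).\]
Equivalently, $V$ is a module over the graded algebra $U_B$ whose generators, of degree one, are the coefficients of the $\xi_i$ in a basis of $B_1$, and whose relations are the coefficients of \eqref{eq:relations}. We write $U=U_{\tA}$.

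Since $N$ is a power of two, these relations are built from commutators and squares. Thus $U_B$ is the restricted enveloping algebra of a graded restricted Lie algebra with finitely many generators of degree one and relations of degree at most $N$. (See \cite{SF} for restricted Lie algebras.) In particular, modules have tensor products and duals: $\xi_i$ acts on a tensor product as $\xi_i\otimes1+1\otimes\xi_i$, and on a dual space by its transpose.

If $B'$ is a quotient of $B$, then there is a map $U_{B'}\to U_B$. If $B\to B'$ has a section, this map is split injective, and $U_B$ is free over $U_{B'}$ by the Poincar\'e--Birkhoff--Witt theorem. This applies to $\tA\to A$, and to setting some variables of $A$ equal to zero. Note that $U_{\F[x_n]}\cong C$.

We allow modules over any field $\K\supseteq\F$. In that case all rings are tacitly extended to $\K$, and dimensions, duals, and tensor products are taken over $\K$.

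A finite-dimensional $U$-module $V$ is \emph{regular} if both $R\otimes V$ and $R\otimes V^*$ become finite-dimensional modulo $\xi_{r+1},\dots,\xi_s$. These are Cohen--Macaulay modules of dimension $d$ over the commutative ring $R\otimes C$. Hence $\xi_{r+1},\dots,\xi_s$ is then a regular sequence on both of them, and also on $\tR\otimes V$ and $\tR\otimes V^*$.

\subsection{Three complexes}
Let $\Lambda$ be the exterior algebra on $e_1,\dots,e_s$, let $e_i^*$ be the contraction dual to $e_i$, and let $Q=\F[z_1,\dots,z_r]$. For a $C$-module $M$, define
\[\C(M)=M\otimes\Lambda\otimes Q,\qquad \partial=\sum_{i=1}^s\xi_ie_i+\sum_{i=1}^r\xi_i^{N-1}z_ie_i^*.\]
This is the complex obtained from Tate's resolution \cite{Tate}, and it computes $\Ext_C(\F,M)$. When $M$ is graded, $\C(M)$ has a cohomological \emph{degree} and a \emph{weight}. The pair (degree, weight) is
\[(0,j)\ \text{ on } M_j,\qquad (1,-1)\ \text{ on } e_i,\qquad (2,-N)\ \text{ on } z_i.\]
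The differential preserves weight, which we indicate by a subscript. We write $\C_B(V)=\C(B\otimes V)$. The usual degree of a Laurent monomial in $z_1,\dots,z_r$ is called its \emph{$z$-degree}.

Let $Z$ be the \v{C}ech complex $\bigoplus_iQ_{z_i}\to\dots\to Q_{z_1\cdots z_r}$, placed in \v{C}ech degrees $0,\dots,r-1$. Let $Q^-=H^r_{(z_1,\dots,z_r)}(Q)$, placed in \v{C}ech degree $r-1$. It is spanned by the monomials with all exponents negative, and $Z/Q\to Q^-$ is a quasi-isomorphism. Define
\[\hC_B(V)=\C_B(V)\otimes_QZ,\qquad \C^-_B(V)=\C_B(V)\otimes_QQ^-,\]
where the \v{C}ech degree is added to the degree. There is a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to H^i\C_B(V)\to H^i\hC_B(V)\to H^i\C^-_B(V)\to H^{i+1}\C_B(V)\to\cdots.
\end{equation}
The element $e_1\cdots e_s/(z_1\cdots z_r)$ has degree $d-1$ and weight $rN-s$. Accordingly, put
\[w(j)=j+rN-s.\]
In weight $w(j)$, the complex $\C^-_B(V)$ lives in the degrees $d-1-p$ with $0\leq p\leq j$.

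Let $\Gamma$ be the \v{C}ech complex, in degrees $0,\dots,d$, that computes $H_\m(R)$ from a homogeneous system of parameters. Put $T=R\otimes Q$ and $\Omega=\Gamma\otimes Z$. Then $\Omega$ is a complex of flat $T$-modules in \v{C}ech degrees $0,\dots,s-1$. In negative $z$-degrees, its only cohomology is
\[E=H^d_\m(R)\otimes Q^-,\quad\text{in \v{C}ech degree } s-1.\]
By (R1), $E$ is a shift of the graded dual of $T$. Its socle is $H^d_\m(R)_0\cdot(z_1\cdots z_r)^{-1}$.

For finite-dimensional $V$, taking the coefficient of $e_1\cdots e_s$ in a product gives a perfect pairing of free $B\otimes Q$-modules
\begin{equation}\label{eq:pairing}
\C_B(V)\times\C_B(V^*)\to B\otimes Q.
\end{equation}
It is compatible with the differentials, since $e_i$ and $e_i^*$ are self-adjoint in characteristic two.

\begin{lemma}\label{lm:duality}
Let $V$ be regular, and let $B$ be $R$ or $\tR$.
\begin{enumerate}
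\item The natural map $\C_B(V)\otimes_T\Omega\to\hC_B(V)$ is a quasi-isomorphism.
\item The map $H^i\hC_B(V)\to H^i\C_B^-(V)$ is injective for $i=d-1$ and bijective for $i<d-1$. The map $H^i\C_B(V)\to H^i\hC_B(V)$ is bijective for $i>d$.
\item The pairing \eqref{eq:pairing} makes $H^{d-1-p}\C^-_B(V)_{w(j)}$ dual to $H^{d+p}\C_B(V^*)_{-j}$. Under this duality, reduction modulo $\eps$ is adjoint to the map induced by $\eps:R\to\tR$.
\item If $j+j'=d-r(N-1)$ and $h(\Delta,t)/[N]^r=\sum_\ell\eta_\ell t^\ell$, then $w(j')=-j$ and
\[\sum_i(-1)^{i-d}\dim H^i\hC_R(V)_{w(j')}=(\eta_j-\eta_{j'})\dim V.\]
\end{enumerate}
\end{lemma}
\begin{proof}
The part of $\partial$ that involves $e_{r+1},\dots,e_s$ is the Koszul differential of a regular sequence. Hence each of the three complexes is quasi-isomorphic to its analogue for the finite-dimensional module $(B\otimes V)/(\xi_{r+1},\dots,\xi_s)$ and the operators $\xi_1,\dots,\xi_r$, shifted up by $d$. It follows that $H^i\C_B(V)=0$ for $i<d$, which gives part 2 by \eqref{eq:les}. It also follows that a power of $\m$ kills the cohomology of all three complexes. So tensoring with $\Gamma$ does not change their cohomology, and this gives part 1.

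In particular, $\C_B^-(V)$ is quasi-isomorphic to $\C_B(V)\otimes_TE$. By \eqref{eq:pairing}, the latter is the graded dual of $\C_B(V^*)$; when $B=\tR$, take the coefficient of $\eps$. Elements of bidegrees $(d-1-p,w(j))$ and $(d+p,-j)$ pair into bidegree $(s-1-2r,\,rN)$, which is that of the socle of $E$. This proves part 3.

Finally, $\sum_p(-1)^p\dim\C_R^-(V)^{d-1-p}_{w(j)}$ is the coefficient of $t^j$ in
\[\dim V\cdot\frac{h(\Delta,t)}{(1-t)^d}\cdot\frac{(1-t)^s}{(1-t^N)^r},\]
that is, $\eta_j\dim V$. Part 4 now follows from \eqref{eq:les} and from part 3 applied to $V^*$.
\end{proof}

\section{Generic modules}

A finite-dimensional $U$-module is \emph{nilpotent} if it has a filtration with trivial quotients. An example is $W_a=U/U_{\geq a}$ for $a\geq 1$. A nonzero finite-dimensional module $V$ is \emph{admissible} if $V\otimes V$ is nilpotent. Nonzero nilpotent modules are admissible, and in characteristic two so are all one-dimensional modules. The class of admissible modules is closed under duals and tensor products.

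For a matrix $\Phi$ over $U$, let $\rho_V(\Phi)$ be the rank of the linear map that $\Phi$ defines between powers of $V$, divided by $\dim V$. We say that $V'$ \emph{dominates} $V$ if $\rho_{V'}(\Phi)\geq\rho_V(\Phi)$ for all $\Phi$. Here $V$ and $V'$ may be defined over different fields. If $W\neq0$ is nilpotent, then $V\otimes W$ dominates $V$, since the matrices involved are block triangular.

We would like to choose $V$ so that certain ranks are as large as possible. The dimension of $V$ is unbounded, so we need to know that a maximum exists.

\begin{lemma}\label{lm:integrality}
There is a positive integer $L$ such that every admissible module $V$ is dominated by an admissible module $V'$ for which $\rho_{V'}$ takes values in $\frac1L\Z$.
\end{lemma}
\begin{proof}
Write $U(\cdot)$ for restricted enveloping algebras, and let $U=U(\g)$. For $c\geq N$, let $\g_c$ be the quotient of $\g$ by the restricted ideal generated by all brackets of $c+1$ generators. It is spanned by the iterated squares of finitely many homogeneous elements. Since $[a^2,b]=[a,[a,b]]$, the subspace $[\g_c,\g_c]$ lies in degrees at most $c$.

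We claim that $a^2\neq0$ for every nonzero homogeneous $a\in\g_c$ of degree larger than $N$. Choose a linear functional $\lambda$ on $\g_c$, supported in the degree of $a$, with $\lambda(a)=1$. Let $\g'=\g_c\oplus\F\zeta$, where $\zeta$ is central of degree $2\deg a$ and $\zeta^2=0$. Keep the bracket on $\g_c$, but declare the square of $b\in\g_c$ to be $b^2+\lambda(b)^2\zeta$. Then $\g'$ is a graded restricted Lie algebra. Its elements of degree one satisfy the relations of $\g$, because $\deg\zeta>N$, and their brackets of length $c+1$ vanish. Hence the projection $\g'\to\g_c$ has a graded section. This section sends $a$ to $a$, and so it sends $a^2$ to $a^2+\zeta\neq0$. The claim follows.

Consequently, any graded central restricted subalgebra of $\g_c$ lying in degrees larger than $N$ is freely generated under squaring by finitely many elements. Its enveloping algebra is a polynomial ring.

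Let $\h_c$ be the part of $\g_c$ in degrees larger than $N$. Then $U(\h_c)$ is a domain, by induction on $c$. Indeed, $U(\h_N)$ is a polynomial ring. The kernel of $\h_{c+1}\to\h_c$ is central, so $U(\h_c)$ is the quotient of $U(\h_{c+1})$ by a central regular sequence of positive degrees. Thus $U(\h_{c+1})$ has a separated filtration whose associated graded ring is a polynomial ring over $U(\h_c)$. Moreover, $U(\g_c)$ is free over $U(\h_c)$ of rank $L=\dim U(\g/\g_{>N})$, which does not depend on $c$.

Now let $V$ be admissible. If $a\in\g$ has large degree, then $a\otimes1+1\otimes a$ vanishes on $V\otimes V$, so $a$ acts on $V$ by a scalar. Hence for large $c$, $V$ is a $\g_c$-module on which the central subalgebra $\z=(\g_c)_{>c}$ acts by a character $\mu$. For a homomorphism $\nu$ from the polynomial ring $U(\z)$ to a field $\K'$, let $V_\nu=U(\g_c)\otimes_{U(\z)}\K'$. This module is finite-dimensional. It is admissible, because $\z$ kills $V_\nu\otimes V_\nu$ and $U(\g_c/\z)$ is a finite-dimensional graded algebra.

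The module $V_0$ is nilpotent, and $V_0\otimes V\cong V_\mu^{\oplus\dim V}$ by the tensor identity for induced modules. So $V_\mu$ dominates $V$. Let $V'=V_\nu$, where $\nu$ is the inclusion of $U(\z)$ into its fraction field $\K'$. As $U(\g_c)$ is free over $U(\z)$ and ranks can only drop under specialization, $V'$ dominates $V_\mu$. Finally, $U(\h_c)\otimes_{U(\z)}\K'$ is a finite-dimensional domain, and hence a division algebra. The module $V'$ is a right vector space of dimension $L$ over it, on which $U$ acts linearly. Therefore $L\rho_{V'}$ is integer-valued.
\end{proof}

Call a $U$-module $V$ \emph{generic in weight $w$} if it is admissible and regular, and the map
\[H^i\hC_B(V\otimes W_a)_w\to H^i\hC_B(V)_w\]
induced by $W_a\to\F$ is surjective for all $a\geq1$, all $i\leq d-1$, and $B\in\{R,\tR\}$.

\begin{proposition}\label{prop:generic}
Given finitely many weights, there is a module $V$ such that both $V$ and $V^*$ are generic in all of them.
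\end{proposition}
\begin{proof}
Let $Z_\ell\subseteq Z$ be the subcomplex spanned by the monomials with all exponents at least $-\ell$. The cohomology of $Z/Z_\ell$ lies in weights larger than $N\ell$, and $B\otimes V\otimes\Lambda$ lies in weights at least $-s$. Hence for one large $\ell$, independent of $V$, the complex $\C_B(V)\otimes_QZ_\ell$ computes the cohomology of $\hC_B(V)$ in all the given weights. In each degree and weight, its differential is a finite matrix over $U$. By Lemma~\ref{lm:duality}(2), only the degrees $d-1-j\leq i\leq d-1$ matter in weight $w(j)$. We obtain a finite list of matrices $\Phi$, and it suffices to make the kernel of each $\Phi$ on $V\otimes W_a$ surject onto its kernel on $V$, and likewise for $V^*$.

Let $V_1$ be the one-dimensional module on which $\xi_1,\dots,\xi_r$ are zero and $\xi_{r+1},\dots,\xi_s$ form a linear system of parameters of $R$. Every module $V$ that dominates $V_1$ is regular. Indeed, the surjectivity of $(\xi_{r+1},\dots,\xi_s):(R_d\otimes V)^d\to R_{d+1}\otimes V$ is a rank condition, and $V^*$ dominates $V_1^*=V_1$.

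By Lemma~\ref{lm:integrality}, among the admissible modules that dominate $V_1$ there is one, $V$, that maximizes $\sum_\Phi(\rho_V(\Phi)+\rho_{V^*}(\Phi))$. Then $\rho_{V\otimes W}(\Phi)=\rho_V(\Phi)$ for every nilpotent $W\neq0$ and every $\Phi$ on the list. If the kernel of $\Phi$ on $V$ has dimension $b$, then its kernel on $V\otimes W_a$ has dimension $b\dim W_a$. Its kernel on $V\otimes\ker(W_a\to\F)$ has dimension at most $b(\dim W_a-1)$. This gives the required surjectivity. The same argument applies to $V^*$, since $V^*\otimes W=(V\otimes W^*)^*$.
\end{proof}

\section{The vanishing lemma}

Let $U_B^*$ be the graded dual of $U_B$; thus $U^*=\bigcup_aW_a^*$. The \emph{large} $U_B$-modules form the smallest class that contains $U_B^*$ and is closed under extensions and directed unions. If $B\to B'$ has a section, then a large $U_B$-module is large over $U_{B'}$, because $U_B$ is free over $U_{B'}$.

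\begin{lemma}\label{lm:vanishing}
Let $Y$ be a large $U$-module. Then
\begin{enumerate}
\item $H^1\C_{\tA}(Y)_0=0$;
\item $H^i\C_A(Y)_w=0$ whenever $i>\max(0,-w)$;
\item $H^0\C_A(Y)_{w+1}=A_1\cdot H^0\C_A(Y)_w$ whenever $w\geq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For any $B$, a cocycle of degree $1$ and weight $0$ in $\C_B(Y)$ has the form $\sum\alpha_ie_i$, where $\alpha_i\in B_1\otimes Y$ satisfy $\xi_i\alpha_j=\xi_j\alpha_i$ for all $i,j$, and $\xi_i^{N-1}\alpha_i=0$ for $i\leq r$. These equations say that the rule $\xi_i(1)=\alpha_i$ extends the $B$-system on $Y$ to $Y\oplus\F$. If this extension splits, the cocycle is a coboundary. Now $\Ext^1_{U_B}(\F,U_B^*)=0$, since $U_B$ is finitely presented and $U_B^*$ is injective as a graded module. The functor $\C_B$ is exact and commutes with directed unions. Hence
\begin{equation}\label{eq:H1}
H^1\C_B(Y)_0=0\quad\text{for every large $U_B$-module } Y.
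\end{equation}
This includes part 1.

We prove parts 2 and 3 for all large $U_A$-modules, by induction on the number $n$ of variables. If $n=0$, then elements of degree $i$ have weight at most $-i$, and both parts are clear. Let $n\geq1$ and $A'=A/(x_n)$. Abbreviate $\C=\C_A(Y)$ and $\C'=\C_{A'}(Y)$. There are exact sequences
\begin{equation}\label{eq:hyperplane}
H^{i-1}\C'_{w+1}\to H^i\C_w\xrightarrow{\,x_n\,}H^i\C_{w+1}\to H^i\C'_{w+1}\to H^{i+1}\C_w.
\end{equation}

For part 2 we may assume that $Y=U_A^*$. If $i=1$ and $w\geq0$, then $x_n$ is surjective in \eqref{eq:hyperplane} by induction. So \eqref{eq:H1} gives $H^1\C_w=0$ for all $w\geq0$. If $i\geq2$ and $w>-i$, then $x_n$ is injective in \eqref{eq:hyperplane} by induction. It therefore suffices to show that $\C[x_n^{-1}]$ has no cohomology in positive degrees.

Filter $\C[x_n^{-1}]$ by the powers of $(x_1,\dots,x_{n-1})$. The associated graded complex is a direct sum of copies of $\C(Y)$, where $C$ acts on $Y$ through the coefficients of $x_n$. As a module over $C\cong U_{\F[x_n]}$, $Y$ is a direct sum of copies of the injective module $C^*$. Hence $\C(Y)$ has no cohomology in positive degrees. To see that the filtration converges, grade $U_A$ by the number of generators that are coefficients of $x_1,\dots,x_{n-1}$. This gives a nonnegative grading of $Y$, which those generators lower by one. The sum of this grading and the degree in $x_1,\dots,x_{n-1}$ is preserved by $\partial$, and the filtration is finite on each of the resulting summands. This proves part 2.

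For part 3, let $w\geq1$. By part 2, $H^0\C_w\to H^0\C'_w$ is surjective. By induction, every element of $H^0\C_{w+1}$ therefore has the same image in $\C'$ as an element of $A_1\cdot H^0\C_w$. The difference lies in $x_nH^0\C_w$.
\end{proof}

We will apply this lemma to tensor squares. For a $U$-module $Y'$, define
\[\X_B(Y')=\C_B(Y')\otimes_{B\otimes Q}\C_B(Y').\]

\begin{lemma}\label{lm:tensor}
Let $Y=Y'\otimes Y'$. The complex $\X_B(Y')$ has a finite filtration by $B\otimes Q$-subcomplexes, natural in the $\tA$-module $B$, with the following properties. Its quotients are copies of $\C_B(Y)$ shifted by the bidegrees $(\ell,-\ell)$, where $0\leq\ell\leq s$. There is exactly one copy with $\ell=s$, and it is a subcomplex.
\end{lemma}
\begin{proof}
Use one prime for the first factor and two for the second, so that the action on $B\otimes Y$ is $\xi_i=\xi_i'+\xi_i''$. Take $e_i=e_i'$ and $\delta_i=e_i'+e_i''$ as new exterior generators. For $i>r$, the $i$-th summand of the differential is $\xi_ie_i+\xi_i''\delta_i$. For $i\leq r$, dropping the index, it is
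\[\xi e+\xi''\delta+z\big((\xi')^{N-1}e^*+\xi f\delta^*\big),\qquad\text{where } f=\sum_{a=0}^{N-2}(\xi')^a(\xi'')^{N-2-a}.\]
Conjugation by the involution $1+zfe^*\delta^*$, which has bidegree $(0,0)$, sends $e$ to $e+zf\delta^*$ and $\delta$ to $\delta+zfe^*$. It fixes $e^*$, $\delta^*$, and all operators with other indices. Since $N$ is a power of two, all the numbers $\binom{N-1}{a}$ are odd, and so $(\xi')^{N-1}+\xi''f=\xi^{N-1}$. The summand thus becomes $\xi e+z\xi^{N-1}e^*+\xi''\delta$.

Hence $\X_B(Y')$ is isomorphic to $\C_B(Y)\otimes\Lambda(\delta_1,\dots,\delta_s)$ with the differential $\partial+\sum\xi_i''\delta_i$. Filter it by the monomials in the $\delta_i$, ordered by their degree $\ell$.
\end{proof}

\section{Squares of cocycles}

Let $X$ be a complex in characteristic two with an involution $\tau$. As in the construction of Steenrod squares \cite{SE}, consider $X[u]$ with the differential $\partial+u(1+\tau)$, where $u$ has degree $1$ and weight $0$. Setting $u=0$ gives exact sequences
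\begin{equation}\label{eq:u}
H^{i-1}(X[u])\xrightarrow{\,u\,}H^i(X[u])\to H^i(X).
\end{equation}
A $\tau$-invariant cocycle of $X$ is \emph{$s$-divisible} if its class in $H(X[u])$ is a multiple of $u^s$. Equivariant chain maps preserve this property. On a tensor square, $\tau$ will always exchange the factors.

The two lemmas of this section point in opposite directions. The first says that the square of the fundamental class is not $s$-divisible.

\begin{lemma}\label{lm:not-divisible}
Let $b\in\Omega$ have \v{C}ech degree $s-1$ and $z$-degree $-r$, and suppose that it represents a nonzero element of the socle of $E$. Then $z_1\cdots z_r\,b\otimes b$ is not $s$-divisible in $X=\Omega\otimes_T\Omega$.
\end{lemma}
\begin{proof}
The complex $X$ splits according to $z$-degree. We work in $z$-degree $-r$ and grade by \v{C}ech degree. The natural maps $\Gamma\otimes_R\Gamma\to\Gamma$ and $Z\to Z\otimes_QZ$ are quasi-isomorphisms, so $H^i(X)=0$ for $i<s-1$. By \eqref{eq:u}, the same holds for $X[u]$. Our cocycle has degree $2s-2$. If it were $s$-divisible, its class would therefore be zero.

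We show that its class is nonzero even in $X[u^{\pm1}]$. Filter this complex by the \v{C}ech degree of $X$. For a flat $T$-module $M$, the map $a\mapsto a\otimes a$ identifies the Frobenius pullback $\Fr^*M$ with the homology of $1+\tau$ on $M\otimes_TM$. This is immediate for free modules and passes to direct limits. The summands $(\Omega^i\otimes\Omega^{i'})\oplus(\Omega^{i'}\otimes\Omega^i)$ with $i\neq i'$ contribute no homology. Since $\Omega$ consists of localizations of $T$, we have $\Fr^*\Omega=\Omega$. Thus the first page of the spectral sequence is $\Omega^i[u^{\pm1}]$ in filtration $2i$ and is zero in odd filtration, with $a\otimes a$ corresponding to $\Fr(a)$. The identity
\[(\partial+u(1+\tau))(a\otimes a+u^{-1}a\otimes\partial a)=u^{-1}\,\partial a\otimes\partial a\]
shows that the differential on the second page is $u^{-1}\partial$. In $z$-degree $-r$, the third page is therefore concentrated in filtration $2s-2$, and the spectral sequence stops there. Our cocycle corresponds to $z_1\cdots z_r\Fr(b)\in E$, which is nonzero by (R2).
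\end{proof}

The second lemma is the heart of the proof, and it is the only place where (R3) is used. For integers $p\geq0$ and $j$, put
\[\sigma(p,j)=d-r(N-1)-2j+N\min(p,1).\]
We call the pair $(p,j)$ \emph{good} if $\sigma(p,j)\geq0$. A good pair is \emph{very good} if $\sigma(p,j)\geq N/3$ or $p\geq2$.

\begin{lemma}\label{lm:divisible}
Let $Y'$ be a $U$-module such that $Y=Y'\otimes Y'$ is large. Let $y\in\C_R(Y')$ be a cocycle of degree $d+p$ and weight $-j$, and let $\omega=z_1\cdots z_r\,y\otimes y$.
\begin{enumerate}
\item If $(p,j)$ is very good, then $\omega$ is $s$-divisible in $\X_R(Y')$.
\item If $(p,j)$ is good, then $\eps\omega$ is $s$-divisible in $\X_{\tR}(Y')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\sigma=\sigma(p,j)\geq 0$ and $p'=\min(p,1)$. The cocycle $\omega$ has degree $2s+2p$ and weight $\sigma-Np'-s$. We will lift it to a complex $\T$ that has almost no cohomology of this weight in degrees above $s+2p$.

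\smallskip
\emph{Step 1: the lift.} The map $F\otimes_A\C_A(Y')\to\C_R(Y')$ is a surjective quasi-isomorphism, so $y$ lifts to a cocycle $\tilde y$. Let $G=F\otimes_AF$. By (R3), $G_i$ is generated in degrees at most $Ni/3$. The element $\tilde\omega=z_1\cdots z_r\,\tilde y\otimes\tilde y$ is an invariant cocycle of $G\otimes_A\X_A(Y')$ that lifts $\omega$. Its component in $G_i\otimes\X_A(Y')$ has degree $2s+2p+i$ in the second factor, and the exterior variables account for at most $2s$ of this. Hence every $z$-monomial in this component is divisible by $z_1\cdots z_r$ and has $z$-degree at least $p+\lceil i/2\rceil$.

Define a decreasing sequence of ideals of $Q$ by
\[J_\kappa=(z_1\cdots z_\kappa)\ \text{ for } 0\leq\kappa\leq r,\qquad J_\kappa=z_1\cdots z_r\,(z_1,\dots,z_r)^{\kappa-r}\ \text{ for }\kappa>r.\]
Put $\nu_i=\lceil(i-1)/3\rceil$ if $\sigma\geq N/3$, and $\nu_i=\lceil i/3\rceil$ otherwise. Since $\nu_i$ is nondecreasing,
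\[\T=\bigoplus_{i\geq0}G_i\otimes_AJ_{p'+\nu_i}\,\X_A(Y')\]
is a $\tau$-stable subcomplex of $G\otimes_A\X_A(Y')$. It contains $\tilde\omega$, because $p'+\nu_i\leq p+\lceil i/2\rceil$.

\smallskip
\emph{Step 2: the cohomology of $\T$.} The ideal $J_\kappa$ has a linear free resolution over $Q$, whose $v$-th term is generated in $z$-degree $\kappa+v$. Here $v=0$ if $\kappa\leq r$, and $0\leq v\leq r-1$ otherwise. For $\kappa=p'+\nu_i$, this gives $v\leq\max(0,\nu_i-1)$.

The complex $\X_A(Y')$ and the quotients in Lemma~\ref{lm:tensor} are free over $Q$. So these resolutions, together with that lemma, build $\T$ by finitely many exact triangles from shifted copies of $\C_A(Y)$, which we call \emph{pieces}. A piece is determined by $i$, $v$, $\ell$, and the degree $\gamma\leq Ni/3$ of a generator of $G_i$. Its degree is shifted up by
\[\ell+2(p'+\nu_i+v)-v-i=\ell+2p'+\lambda,\qquad\text{where }\lambda=2\nu_i+v-i.\]
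Weight $\sigma-Np'-s$ in the piece corresponds to the following weight in $\C_A(Y)$:
\begin{equation}\label{eq:weight}
w=(\ell-s)+\sigma+N(\nu_i+v)-\gamma.
\end{equation}
With either choice of $\nu_i$ we have $\sigma+N\nu_i\geq Ni/3$, and hence $w\geq\ell-s$. By Lemma~\ref{lm:vanishing}(2), the piece has no cohomology of this weight in degrees above
\begin{equation}\label{eq:bound}
\ell+2p'+\lambda+\max(0,-w)\ \leq\ s+2p'+\lambda.
\end{equation}
If $\nu_i=0$, then $\lambda\leq0$. Otherwise $\lambda\leq3\nu_i-1-i$. Therefore $\lambda\leq0$ for all pieces when $\sigma\geq N/3$, and $\lambda\leq1$ in any case.

If $(p,j)$ is very good, it follows that $\T$ has no cohomology of our weight in degrees above $s+2p$. By \eqref{eq:u}, $\tilde\omega$ is then $s$-divisible. This proves part 1, and also part 2 for very good pairs.

\smallskip
\emph{Step 3: the borderline case.} It remains to prove part 2 when $p=p'$ and $\nu_i=\lceil i/3\rceil$. Put $D=s+2p+1$. By Step 2 and \eqref{eq:u}, the class of $\tilde\omega$ is $u^{s-1}\alpha$ for some $\alpha\in H^D(\T[u])$. By \eqref{eq:u} again, it suffices to show that the composition
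\begin{equation}\label{eq:composition}
H^D(\T)\to H^D\X_R(Y')\xrightarrow{\,\eps\,}H^D\X_{\tR}(Y')
\end{equation}
vanishes in weight $\sigma-Np-s$. We keep $\T$ fixed and prove this for all $\sigma\geq0$ at once. The estimates of Step 2 hold for all these weights.

If $\lambda=1$, then $3\nu_i=i+2$, and so $N\nu_i-\gamma\geq1$. Thus $w>\ell-s$ by \eqref{eq:weight}. By \eqref{eq:bound}, a piece can therefore have cohomology in degree $D$ only if $\lambda=1$ and $\ell=s$. Let $\T'\subseteq\T$ be the subcomplex given by the copy with $\ell=s$ in Lemma~\ref{lm:tensor}. Then $H^D(\T')\to H^D(\T)$ is surjective in our weights.

For each piece of $\T'$, the sum of the groups $H^D$ over all $\sigma\geq0$ is either zero or of the form $\bigoplus_{w\geq w_0}H^0\C_A(Y)_w$ with $w_0\geq1$. By Lemma~\ref{lm:vanishing}(3), this $A$-module is generated by its part with $\sigma=0$. No piece has cohomology above degree $D$ in these weights, so $H^D$ is right exact on the triangles that build $\T'$. Hence the corresponding module for $\T'$ is also generated by its part with $\sigma=0$. Since \eqref{eq:composition} is $A$-linear, we may assume that $\sigma=0$.

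The image of $\T'$ in $\X_R(Y')$ lies in $z_1^p$ times the copy of $\C_R(Y)$ with $\ell=s$. There, degree $D$ and weight $-Np-s$ correspond to degree $1$ and weight $0$. So on $H^D(\T')$, the composition \eqref{eq:composition} factors through
\[\eps:H^1\C_R(Y)_0\to H^1\C_{\tR}(Y)_0.\]
This map in turn factors through $H^1\C_{\tA}(Y)_0$, which is zero by Lemma~\ref{lm:vanishing}(1).
\end{proof}

\section{Proof of the main result}

Combining the two lemmas of Section~5 gives the following vanishing statement.

\begin{proposition}\label{prop:key}
Let $V$ be generic in weight $w(j)$.
\begin{enumerate}
\item If $(p,j)$ is very good, then $H^{d-1-p}\hC_R(V)_{w(j)}=0$.
\item If $(p,j)$ is good, then the reduction map $H^{d-1-p}\hC_{\tR}(V)_{w(j)}\to H^{d-1-p}\hC_R(V)_{w(j)}$ is zero.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(B,\eps_B)$ be $(R,1)$ in the first case and $(\tR,\eps)$ in the second. Suppose that a class $x\in H^{d-1-p}\hC_B(V)_{w(j)}$ has nonzero image $\bar x$ in the cohomology of $\hC_R(V)$. By parts 2 and 3 of Lemma~\ref{lm:duality}, there is a cocycle $y\in\C_R(V^*)$ of degree $d+p$ and weight $-j$ whose pairing with $\bar x$ is a nonzero element of the socle of $E$.

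Let $Y'=V^*\otimes U^*=\bigcup_a(V\otimes W_a)^*$, which contains $V^*$. Since $V$ is admissible, $V^*\otimes V^*\otimes U^*$ is a directed union of nilpotent modules. Hence
\[Y'\otimes Y'\cong(V^*\otimes V^*\otimes U^*)\otimes U^*\]
is large. By Lemma~\ref{lm:divisible}, the cocycle $\eps_Bz_1\cdots z_r\,y\otimes y$ is $s$-divisible in $\X_B(Y')$. It is then already $s$-divisible in $\X_B((V\otimes W_a)^*)$ for some $a$.

As $V$ is generic, $x$ lifts to the cohomology of $\hC_B(V\otimes W_a)$. The module $V\otimes W_a$ is an iterated extension of copies of $V$, so it is regular. By Lemma~\ref{lm:duality}(1), the lift is represented by a cocycle of $\C_B(V\otimes W_a)\otimes_T\Omega$. By \eqref{eq:pairing}, such a cocycle is a $B\otimes Q$-linear chain map
\[\psi:\C_B((V\otimes W_a)^*)\to B\otimes_R\Omega.\]
Let $\bar\psi$ be its reduction to $R$, and put $b=\bar\psi(y)\in\Omega$. The equivariant chain map $\psi\otimes\psi$ sends our cocycle to $\eps_Bz_1\cdots z_r\,b\otimes b$. Its target $B\otimes_R(\Omega\otimes_T\Omega)$ is a direct sum of one or two copies of $\Omega\otimes_T\Omega$. Hence $z_1\cdots z_r\,b\otimes b$ is $s$-divisible in $\Omega\otimes_T\Omega$.

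The element $b$ has degree $s-1-2r$. Its component $b_0$ in the top \v{C}ech degree $s-1$ has $z$-degree $-r$ and represents the pairing of $\bar x$ with $y$. All other components have larger $z$-degree. Passing to $z$-degree $-r$, we find that $z_1\cdots z_r\,b_0\otimes b_0$ is $s$-divisible. This contradicts Lemma~\ref{lm:not-divisible}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $m,d\geq 1$, let $\Delta\in S(m,d-1)$, and let $N\geq3(m+1)$ be a power of two. Then $g^{(N-1)}(\Delta)\geq0$. Consequently, $g^{(i)}(\Delta)\geq0$ for all $i\geq6m+3$.
\end{theorem}
\begin{proof}
Fix $0\leq j\leq d/2$, and let $r$ and $j'$ be as in Lemma~\ref{lm:coefficient}. Put $b=j-j'$, so that $1\leq b\leq N-1$. Then
\[\sigma(0,j')=b,\qquad\text{and for } p\geq1,\quad \sigma(p,j')=N+b,\quad\sigma(p,j)=N-b.\]
By Proposition~\ref{prop:generic}, choose $V$ such that $V$ and $V^*$ are generic in the weights $w(j)$ and $w(j')$. Write $H^i=H^i\hC_R(V)_{w(j')}$ and $\widetilde H^i=H^i\hC_{\tR}(V)_{w(j')}$. The sequence $0\to R\xrightarrow{\eps}\tR\to R\to0$ gives exact sequences
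\[\widetilde H^i\to H^i\xrightarrow{\,\beta\,}H^{i+1}\xrightarrow{\,\eps\,}\widetilde H^{i+1}.\]

For $p\geq1$, the pair $(p,j')$ is very good, so $H^i=0$ for $i\leq d-2$. By Lemma~\ref{lm:duality}, for $p\geq1$ the space $H^{d+p}$ is dual to $H^{d-1-p}\hC_R(V^*)_{w(j)}$, and similarly for $\widetilde H^{d+p}$. For $p\geq2$, the pair $(p,j)$ is very good, so $H^i=0$ for $i\geq d+2$. Lemmas~\ref{lm:coefficient} and \ref{lm:duality}(4) now give
\[g_j^{(N-1)}(\Delta)\cdot\dim V=\dim H^d-\dim H^{d-1}-\dim H^{d+1}.\]

Suppose first that $b\leq N/2$. Then $(1,j)$ is very good, so $H^{d+1}=0$. Since $(0,j')$ is good, the map $\widetilde H^{d-1}\to H^{d-1}$ is zero. Hence $\beta:H^{d-1}\to H^d$ is injective.

Suppose next that $b>N/2$. Then $(0,j')$ is very good, so $H^{d-1}=0$. The map $\eps:H^{d+1}\to\widetilde H^{d+1}$ is adjoint to the reduction map for $V^*$ and the good pair $(1,j)$, so it is zero. Hence $\beta:H^d\to H^{d+1}$ is surjective.

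In both cases $g_j^{(N-1)}(\Delta)\geq0$. The smallest power of two with $N\geq3(m+1)$ satisfies $N/2\leq3m+2$, that is, $N-1\leq6m+3$. The last statement thus follows from Proposition~\ref{prop:hierarchy}.
\end{proof}

\begin{remark}
The proof uses only (R1)--(R3). It therefore applies to the $h$-polynomial of any standard graded $\F$-algebra with these three properties.
\end{remark}

Our first corollary answers the minimization part of \cite[Question 6.4]{NZ1} up to the same constant factor.

\begin{corollary}\label{cor:g}
Let $d\geq3$, let $\Delta\in S(m,d-1)$ have $n$ vertices, and put $M=6m+3$. Then $n\geq d+\lceil d/M\rceil$, and for $1\leq k\leq d/2$,
\[g_k(\Delta)\ \geq\ g_k(K(M,d-1))+\big(n-d-\lceil d/M\rceil\big)\,g_{k-1}(K(M,d-3)).\]
Moreover, if $d\geq2M$, then
\[(M+1)^{\lfloor(d-2M)/(4M)\rfloor}\ \leq\ \min_{\Delta\in S(m,d-1)}g_{\lfloor d/2\rfloor}(\Delta)\ \leq\ (m+1)^{\lceil d/m\rceil}.\]
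\end{corollary}
\begin{proof}
The polynomials $t^jP_{d-2j,M}$ are symmetric about $d/2$ and unimodal. By Theorem~\ref{thm:main}, every term of \eqref{eq:expansion} with $i=M$ thus makes a nonnegative contribution to $g_k$. Keeping the terms with $g_0^{(M)}=1$ and $g_1^{(M)}=n-d-\lceil d/M\rceil\geq 0$ gives the first statement.

Since $[M+1]^2=\sum_{a=0}^Mt^{M-a}[2a+1]$, the polynomial $[M+1]^4$ is the sum of $(M+1)t^{2M}$ and a nonnegative symmetric unimodal polynomial. Hence multiplying a symmetric unimodal polynomial by $[M+1]^4$ multiplies its middle $g$-number by at least $M+1$. For $d'\geq2M$, the middle $g$-number of $K(M,d'-1)$ is positive; see \cite[Remark 2.9]{NZ1}. This gives the lower bound. The upper bound holds because $K(m,d-1)$ has at most $(m+1)^{\lceil d/m\rceil}$ facets.
\end{proof}

For $d\geq6M$, the logarithms of both bounds are within absolute constant factors of $\frac dm\log(m+1)$.

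\begin{corollary}\label{cor:arc}
If $\Delta\in S(m,d-1)$, then $h(\Delta,t)\neq0$ whenever $|t|=1$ and $|\arg t|<\pi/(3m+2)$.
\end{corollary}
\begin{proof}
For such $t$ and for $1\leq a\leq6m+4$, the number $t^{-(a-1)/2}[a]$ is real and positive. Theorem~\ref{thm:main} and \eqref{eq:expansion} then give $t^{-d/2}h(\Delta,t)>0$.
\end{proof}

The length of this arc is optimal up to a factor of six, since for $d\geq m$ the $h$-polynomial of $K(m,d-1)$ has a zero of argument $2\pi/(m+1)$.

\section{Open problems}

The main problem left by this paper is to replace $6m+3$ with $m$. Our argument loses in two places. First, $N$ must be a power of two, so that the relation $\xi^N=0$ is preserved by tensor products. This costs a factor of up to two.

\begin{question}
Does $g^{(N-1)}\geq0$ hold on $S(m,d-1)$ for every integer $N\geq3(m+1)$?
\end{question}

Second, a factor of three arises in Step 2 of Lemma~\ref{lm:divisible}. There the matrices satisfy $\xi^N=0$ already over the polynomial ring, and the missing faces are used to deform them only to first order. To reach $N=m+1$, one would presumably have to work with matrices for which $\xi^N$ is a generic element of the Stanley--Reisner ideal. The example to keep in mind is the boundary of an $m$-simplex, where a cyclic matrix with entries $x_0,\dots,x_m$ satisfies $\xi^{m+1}=x_0\cdots x_m$.

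A natural test case is the inequality $g_3^{(2)}\geq 0$ on $S(2,5)$, the class studied in \cite[Section 5]{NZ1}.

\begin{question}
Does every sphere in $S(2,5)$ with $n$ vertices satisfy $g_3\geq n-8$?
\end{question}

{\small
\begin{thebibliography}{99}

\bibitem{Adi} K.~Adiprasito, Combinatorial Lefschetz theorems beyond positivity, arXiv:1812.10454.

\bibitem{AKOPP} K.~Adiprasito, E.~Katz, R.~Oba, S.~A.~Papadakis, and V.~Petrotou, Frobenius identities for the volume map on Cohen--Macaulay rings, arXiv:2605.02479.

\bibitem{APP} K.~Adiprasito, S.~A.~Papadakis, and V.~Petrotou, Anisotropy, biased pairings, and the Lefschetz property for pseudomanifolds and cycles, arXiv:2101.07245.

\bibitem{BaH} J.~Backelin and J.~Herzog, On Ulrich-modules over hypersurface rings, in \emph{Commutative Algebra}, MSRI Publ.\ 15, Springer, 1989, 63--68.

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay Rings}, revised ed., Cambridge Univ.\ Press, 1998.

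\bibitem{CD} R.~Charney and M.~Davis, The Euler characteristic of a nonpositively curved, piecewise Euclidean manifold, \emph{Pacific J.\ Math.} 171 (1995), 117--137.

\bibitem{DO} M.~W.~Davis and B.~Okun, Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups, \emph{Geom.\ Topol.} 5 (2001), 7--74.

\bibitem{Eis} D.~Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Springer, 1995.

\bibitem{FL} D.~R.~Farkas and P.~A.~Linnell, Congruence subgroups and the Atiyah conjecture, \emph{Contemp.\ Math.} 420 (2006), 89--102.

\bibitem{Gal} \'S.~R.~Gal, Real root conjecture fails for five- and higher-dimensional spheres, \emph{Discrete Comput.\ Geom.} 34 (2005), 269--284.

\bibitem{GKN} M.~Goff, S.~Klee, and I.~Novik, Balanced complexes and complexes without large missing faces, \emph{Ark.\ Mat.} 49 (2011), 335--350.

\bibitem{KX} K.~Karu and E.~Xiao, On the anisotropy theorem of Papadakis and Petrotou, \emph{Algebr.\ Comb.} 6 (2023), 1313--1330.

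\bibitem{MW} P.~McMullen and D.~W.~Walkup, A generalized lower-bound conjecture for simplicial polytopes, \emph{Mathematika} 18 (1971), 264--273.

\bibitem{MN} S.~Murai and E.~Nevo, On the generalized lower bound conjecture for polytopes and spheres, \emph{Acta Math.} 210 (2013), 185--202.

\bibitem{Nevo} E.~Nevo, Remarks on missing faces and generalized lower bounds on face numbers, \emph{Electron.\ J.\ Combin.} 16(2) (2009), R8.

\bibitem{NN} E.~Nevo and E.~Novinsky, A characterization of simplicial polytopes with $g_2=1$, \emph{J.\ Combin.\ Theory Ser.\ A} 118 (2011), 387--395.

\bibitem{NZ1} I.~Novik and H.~Zheng, Simplicial spheres with $g_k=1$, arXiv:2601.10072.

\bibitem{NZ2} I.~Novik and H.~Zheng, Lower bounds on the $g$-numbers of spheres without large missing faces, arXiv:2604.16905.

\bibitem{PP} S.~A.~Papadakis and V.~Petrotou, The characteristic 2 anisotropicity of simplicial spheres, arXiv:2012.09815.

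\bibitem{Stanley80} R.~P.~Stanley, The number of faces of a simplicial convex polytope, \emph{Adv.\ Math.} 35 (1980), 236--238.

\bibitem{SE} N.~E.~Steenrod and D.~B.~A.~Epstein, \emph{Cohomology Operations}, Ann.\ of Math.\ Stud.\ 50, Princeton Univ.\ Press, 1962.

\bibitem{SF} H.~Strade and R.~Farnsteiner, \emph{Modular Lie Algebras and Their Representations}, Marcel Dekker, 1988.

\bibitem{Tate} J.~Tate, Homology of Noetherian rings and local rings, \emph{Illinois J.\ Math.} 1 (1957), 14--27.

\end{thebibliography}
}
\end{document}
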